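\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\bf P}}
\def\C{{\cal C}}
\def\pc{p_{\rm c}}
\def\Dim{{\rm Dim}}
\def\Cr{{\sf Cr}}
\def\st{\, ; \;}

\title{Isoperimetric dimension and the critical probability of plane
triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Site percolation on a triangulation of the plane is self-dual at density
$1/2$. Benjamini and Schramm conjectured in 1996 that such a triangulation,
if of bounded degree, has $\pc\le 1/2$ when its isoperimetric dimension is
at least $2$, and even when its isoperimetric profile is merely
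superlogarithmic. We prove the first assertion and disprove the second.
Dimension $2$ is the exact threshold: for every $d<2$ there is a bounded
degree triangulation of dimension at least $d$ with $\pc>1/2$. The positive
result rests on a duality identity for a quadratic form defined by the
percolation interfaces.
\end{abstract}

\section{Introduction} \label{sect:intro}

Site percolation on the triangular lattice has critical probability
$\pc=1/2$; see Kesten \cite{Kes}. The value comes from self-duality: a
cluster of one colour is finite exactly when a cycle of the other colour
surrounds it. Every triangulation of the plane has this property. Yet a
triangulation shaped like a thin tube has $\pc=1$, so some hypothesis has
to replace the symmetries of the lattice. Benjamini and Schramm \cite{BS}
proposed an isoperimetric one. Let $\partial A$ denote the set of vertices
outside $A$ with a neighbour in $A$, and put
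\[
\iota_d(G):=\inf\left\{\frac{|\partial A|}{|A|^{1-1/d}} \st
A \hbox{ finite and nonempty}\right\},
\quad
\Dim(G):=\sup\{d\ge 1\st \iota_d(G)>0\}.
\]
According to their Conjecture 3, a plane triangulation $G$ of bounded
degree satisfies $\pc(G)\le 1/2$ if $\Dim(G)\ge 2$, and more generally if
\begin{equation} \label{eq:log}
|\partial A|\ge f(|A|)\log|A|
\end{equation}
for all finite nonempty $A$ and some function $f$ tending to infinity.
We decide both statements.
\begin{itemize}
\item Every plane triangulation of bounded degree and {\bf isoperimetric
dimension at least two} has $\pc\le 1/2$ (Theorem \ref{thm:main}). No
symmetry, growth bound or curvature condition is assumed.
\item There are {\bf counterexamples in dimensions arbitrarily close to
two}. For each $d<2$, some plane triangulation of bounded degree has
$\iota_d>0$ and $\pc>1/2$. Under the hypothesis $\Dim(G)>1$, which is far
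stronger than (\ref{eq:log}), the critical probability can be arbitrarily
close to $1$ (Theorem \ref{thm:example}).
\end{itemize}
The conjecture has a further clause, on strict inequality for nonamenable
triangulations, which is not treated here.

The closest earlier work is that of Georgakopoulos and Panagiotis
\cite{GP}. Under (\ref{eq:log}), they obtained the bound $1/2$ for bond
percolation, and the bound $1-1/(\Delta-1)$ for site percolation when the
degrees are at most $\Delta$. Theorem \ref{thm:example} shows that any such
bound for site percolation must tend to $1$ with $\Delta$. Triangulations
of minimum degree at least $6$ have dimension at least $2$, by Angel,
Benjamini and Horesh \cite{ABH}, and for this special class Haslegrave and
Panagiotis \cite{HP} proved $\pc\le 2/3$. Kozma \cite{Koz} proved $\pc<1$
for planar graphs of polynomial growth and dimension greater than $1$.

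Our argument has a parallel in the work of H\"aggstr\"om, Jonasson and Lyons \cite{HJL}. By
counting the faces of plane subgraphs with Euler's formula, they found an
exact identity $\beta(G)+\delta(G^\dagger)=1$ between isoperimetric
constants of a regular tessellation and of its dual. They used the
constants to exclude large clusters in one model, and planar duality to
produce an infinite cluster in the dual model. Linear isoperimetric
constants are of no help on an amenable graph, and we work with a
quadratic form that obeys an identity of the same shape.

Section \ref{sect:background} collects the standard facts that we use.
Section \ref{sect:identity} proves the identity and draws from it a
crossing estimate at density $1/2$. That estimate involves an $\ell^2$
energy, whereas dimension $2$ provides flows to infinity only in $\ell^r$
for $r>2$. In Section \ref{sect:main}, we close this gap by showing that
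the exponent rises above $2$ as soon as the density falls below $1/2$.
The counterexamples are built in Section \ref{sect:example}, which is
independent of Sections \ref{sect:identity} and \ref{sect:main}.

The identity is elementary and can be stated at once. Colour the vertices
of a finite triangulation of the sphere by fair coin tosses. The interfaces
between the colours are cycles in the dual graph, and each of them cuts the
dual graph into pieces. On the sides of every triangle $T$, put three real
charges with sum zero, forming a vector $x_T$. Let $B(x)$ be the expected
sum, over interfaces and their pieces, of the squared total charge of the
piece. If $x^\dagger$ arises by turning each $x_T$ through a right angle,
then Theorem \ref{thm:identity} says that
\[
B(x)+B(x^\dagger)=\frac12\sum_T|x_T|^2 .
\]
The proof counts cycles while the endpoint of a path is moved around a
triangle. This move is Smirnov's colour switching \cite{Smi}, in the form
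given to it by Khristoforov and Smirnov \cite{KS}.

\section{Background} \label{sect:background}

We fix terminology and state the results to be quoted. For percolation in
general, see Grimmett \cite{Gr}.

\subsection{Triangulations} \label{sect:triang}

All graphs are simple, except possibly planar duals. A {\bf plane
triangulation} is an infinite, connected, locally finite graph, embedded in
the plane without accumulation points, all of whose faces are triangles. In
such a graph, every finite nonempty connected set $A$ of vertices is
surrounded by a cycle whose vertices lie in $\partial A$.

A set of edges is {\bf even} if each vertex meets an even number of them. A
finite even set in a plane triangulation is the boundary modulo $2$ of a
unique finite set of triangles. The number of these triangles is its {\bf
area}. Area is subadditive under addition modulo $2$.

\subsection{Site percolation}

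Under $\P_p$, the vertices are independently {\bf black} with probability
$p$ and {\bf white} otherwise. The critical probability $\pc(G)$ is the
infimum of those $p$ for which an infinite black cluster has positive
probability.

Consider events that depend on finitely many vertices. Harris's inequality
says that two increasing events, or two decreasing ones, are positively
correlated. The BK inequality says that an increasing event $A$ occurs on
$k$ disjoint sets of vertices with probability at most $\P_p(A)^k$; see
\cite[Chapter 2]{Gr} for both. By Talagrand \cite[Corollary 1.2]{Tal},
there is an absolute constant $c>0$ such that if $A$ is increasing and each
vertex is pivotal for $A$ with $\P_p$-probability at most $\eta$, then
\begin{equation} \label{eq:tal}
\frac{d}{dp}\P_p(A)\ge c\log(1/\eta)\,\P_p(A)\bigl(1-\P_p(A)\bigr).
\end{equation}

\subsection{Networks and square tilings} \label{sect:networks}

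A {\bf network} is a finite graph $H$ with two nonadjacent vertices $s$ and
$t$, the {\bf terminals}, such that the graph $H+st$ obtained by adding the
edge $st$ is planar. The remaining vertices are {\bf inner}. A {\bf
crossing} is a self-avoiding path from $s$ to $t$. It is black if its inner
vertices are black, and $\Cr_p(H)$ denotes the $\P_p$-probability that a
black crossing exists. The {\bf conductance} of $H$ is
\[
\C(H):=\min\Bigl\{\sum_{uv\in E(H)}\bigl(f(u)-f(v)\bigr)^2\st
f(s)=0,\ f(t)=1\Bigr\}.
\]
For a set $U$ of inner vertices, let $H[U]$ be the network induced on
$U\cup\{s,t\}$. Restricting a minimizer shows that
\begin{equation} \label{eq:parallel}
\C(H[U])+\C(H[U'])\le\C(H)\qquad\hbox{if } U\cap U'=\emptyset .
\end{equation}

Suppose that $H$ is connected, embed $H+st$ in the sphere, and put
$h:=\C(H)$. The minimizer $f$ is harmonic at the inner vertices, and its
gradient is an acyclic flow of strength $h$ from $s$ to $t$. There is a
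conjugate function $g$ on the faces of $H+st$ whose increment across each
edge of $H$ equals the increment of $f$ along that edge. It takes the
values $0$ and $h$ on the two faces at $st$ and is harmonic at all other
faces. To an edge $uv$ of $H$ with adjacent faces $F$ and $F'$, assign the
{\bf tile}
\[
[f(u),f(v)]\times[g(F),g(F')] ,
\]
which is a square or a point. The theorem of Brooks, Smith, Stone and Tutte
\cite{BSST} says that the tiles have disjoint interiors and that their
union is $[0,1]\times[0,h]$. By the maximum principle, the nonempty sets
$\{f\le a\}$ and $\{f\ge a\}$ are connected in $H$, and the nonempty sets
$\{g\le a\}$ and $\{g\ge a\}$ are connected through edges dual to those
of $H$.

\section{A duality identity and crossing probabilities}
\label{sect:identity}

The tool that we need at density $1/2$ is the following.

\begin{prop} \label{prop:half}
For every $M<\infty$, there is an $\eta(M)<1$ such that
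$\Cr_{1/2}(H)\le\eta(M)$ for all networks $H$ with $\C(H)\le M$.
\end{prop}

\begin{rmk}
Crossing estimates of this kind were conjectured by Benjamini \cite{Ben}.
Peled \cite{Pel} proved versions for packings in which $1/2$ is replaced by
a small absolute constant.
\end{rmk}

We shall derive Proposition \ref{prop:half} from the identity announced in
the introduction. Let $G$ be a finite triangulation of the sphere, and
regard its cubic dual $G^\dagger$ as a topological space. Under $\P_{1/2}$,
the dual edges that separate vertices of different colours form a uniformly
distributed even set. This set is a union of disjoint cycles, the {\bf
interfaces}. For a cycle $\gamma$ of $G^\dagger$, write $P(\gamma)$ for the
probability that $\gamma$ is an interface.

For each triangle $T$, mark a point on each of the three dual edges at $T$,
one third of the way along it, and list these points counterclockwise as
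$m_{T,0},m_{T,1},m_{T,2}$. Let $V$ be the plane of vectors in $\R^3$ whose
coordinates sum to zero, and let $J$ be a rotation of $V$ through $\pi/2$.
Given $x=(x_T)$ with all $x_T\in V$, put $x^\dagger:=(Jx_T)$. Place the
charge $x_T(i)$ at $m_{T,i}$, write $x(D)$ for the total charge in a set
$D$, and define
\[
B(x):=\sum_\gamma P(\gamma)\sum_D x(D)^2 ,
\]
where $D$ ranges over the components of $G^\dagger\setminus\gamma$.

\begin{thm} \label{thm:identity}
For every finite triangulation of the sphere and every $x$,
\[
B(x)+B(x^\dagger)=\frac12\sum_T|x_T|^2 .
\]
\end{thm}

\begin{proof}
For marked points $m$ and $m'$, let $K(m,m')$ be the sum of $P(\gamma)$
over those $\gamma$ for which $m$ and $m'$ lie in the same component of
$G^\dagger\setminus\gamma$. Then
\[
B(x)=\sum_{T,T'}B_{T,T'}(x_T,x_{T'}),
\qquad
B_{T,T'}(y,y'):=\sum_{i,j}y(i)\,y'(j)\,K(m_{T,i},m_{T',j}).
\]

Let $L$ be the expected number of interfaces. An interface uses a given
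dual edge with probability $1/2$, and a given dual vertex with probability
$3/4$. Hence $K(m_{T,i},m_{T,j})$ equals $L-1/2$ if $i=j$ and $L-3/4$
otherwise. Consequently, $B_{T,T}(y,y)=|y|^2/4$ for $y\in V$. It remains to
prove that
\begin{equation} \label{eq:offdiag}
B_{T,T'}(Jy,Jy')=-B_{T,T'}(y,y')\qquad\hbox{for } T\ne T'
\hbox{ and } y,y'\in V .
\end{equation}

Subdivide $G^\dagger$ at the marked points. For $m\ne m'$, let
$\Omega(m,m')$ consist of the edge sets that have odd degree exactly at $m$
and $m'$. Each of them is the disjoint union of a path from $m$ to $m'$ and
some cycles, and there are as many of them as there are even sets. A cycle
$\gamma$ can be contained in a member of $\Omega(m,m')$ only if some path
joins $m$ to $m'$ in $G^\dagger\setminus\gamma$. In that case, adding such
a path modulo $2$ is a bijection from the even sets containing $\gamma$ to
the members of $\Omega(m,m')$ containing $\gamma$. Therefore $K(m,m')$ is
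the mean number of cycles in a uniform member of $\Omega(m,m')$.

Remove the two tripods that join $T$ and $T'$ to their marked points. What
is left of a member of $\Omega(m_{T,i},m_{T',j})$ is a set $\xi$ of
disjoint cycles and arcs. An odd number of arc ends lie at the marked
points of $T$, and an odd number lie at those of $T'$. Conversely, each
such $\xi$ has exactly one completion for each pair $(i,j)$. Let
$n_\xi(i,j)$ be the number of cycles in this completion. Then
$B_{T,T'}(y,y')$ is the average over $\xi$ of
\begin{equation} \label{eq:xi}
\sum_{i,j}y(i)\,y'(j)\,n_\xi(i,j).
\end{equation}

If $\xi$ has only one end at $T$, then $n_\xi$ does not depend on $i$, and
(\ref{eq:xi}) vanishes. The same applies to $T'$. Suppose that there are
three ends at each, so that the completion joins the two ends other than
$i$ at $T$, and the two ends other than $j$ at $T'$. Either one or three
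arcs run from $T$ to $T'$.

If there is one, from $m_{T,a}$ to $m_{T',b}$, then $n_\xi(i,j)$ is a
constant plus ${\bf 1}_{\{i=a\}}+{\bf 1}_{\{j=b\}}$, and (\ref{eq:xi})
vanishes again. If there are three, joining $m_{T,i}$ to $m_{T',\tau(i)}$,
then $n_\xi(i,j)$ is a constant plus ${\bf 1}_{\{j=\tau(i)\}}$, so
(\ref{eq:xi}) is the inner product of $y$ and $y'\circ\tau$. Three disjoint
arcs between two points of the sphere have opposite cyclic orders at their
two ends. Thus $y'\mapsto y'\circ\tau$ is a reflection of $V$. A reflection
anticommutes with $J$, which gives (\ref{eq:offdiag}).
\end{proof}

Both terms on the left of the identity are nonnegative, so each is bounded
by the right-hand side.

\begin{cor} \label{cor:loops}
Let $T_0$ and $T_1$ be triangles of $G$. Let $\varphi$ be an antisymmetric
function on oriented edges whose counterclockwise sum is $1$ around $T_0$,
$-1$ around $T_1$, and $0$ around all other triangles. Then the expected
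number of interfaces that avoid $T_0$ and $T_1$ and separate them is at
most $1+\sum_e\varphi(e)^2$, the sum being over unoriented edges.
\end{cor}

\begin{proof}
Let $x_T$ list the values of $\varphi$ counterclockwise around $T$, except
that we subtract $1$ from one coordinate of $x_{T_0}$ and add $1$ to one
coordinate of $x_{T_1}$. Then every $x_T$ lies in $V$, and
$\sum_T|x_T|^2\le 4\sum_e\varphi(e)^2+4$. The two contributions of
$\varphi$ to each dual edge cancel, leaving a charge $-1$ next to $T_0$ and
a charge $1$ next to $T_1$. Hence $B(x)$ is at least twice the expectation
in question. Theorem \ref{thm:identity} gives
$B(x)\le\frac12\sum_T|x_T|^2$.
\end{proof}

This settles Proposition \ref{prop:half} for small $M$:

\begin{lem} \label{lem:sqrt}
Every network $H$ satisfies $\Cr_{1/2}(H)\le 10\sqrt{\C(H)}$.
\end{lem}

\begin{proof}
We may assume that $H$ is connected. Draw $H+st$ as a ring, with the two
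faces at $st$ as its inside and its outside. Arrange concentrically a
triangle $R_0$, copies $R_1,\ldots,R_{2k}$ of this ring, and a triangle
$R_{2k+1}$. Let $s_i$ be the copy of $s$ in $R_i$, or any vertex of $R_i$
if $i\in\{0,2k+1\}$, and add the edges $s_is_{i+1}$.

On each copy of $H$, let $\varphi$ be the gradient of the minimizer $f$.
Let $\varphi$ vanish on the copies of $st$ and on the edges $s_is_{i+1}$.
Let it equal $1/3$ on the edges of the two triangles, oriented so that its
sum around the centre is the same for every $R_i$. Then $\varphi$ sums to
zero around all faces except the innermost and the outermost, which will
serve as $T_0$ and $T_1$. Moreover, $\sum\varphi^2=2k\,\C(H)+2/3$.

We triangulate the other faces and extend $\varphi$, keeping the sums zero.
Fix $\varepsilon>0$. If an edge on the boundary of such a face has value
$a$ with $|a|>\varepsilon$, glue to it a triangle with a new vertex and two
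new edges of value $a/2$. Repeat this until all values on the boundary are
at most $\varepsilon$ in modulus. For each side of an original edge, this
adds at most $a^2(1/2+1/4+\cdots)=a^2$ to $\sum\varphi^2$. The faces that
remain have total perimeter $O(1/\varepsilon)$, where $H$ and $k$ are
fixed.

Along the boundary walk $v_1,\ldots,v_n$ of a remaining face, $\varphi$ has
a primitive. Insert a cycle of new vertices $w_1,\ldots,w_n$, join $w_i$ to
$v_i$ and $v_{i+1}$, and give $w_i$ the value of the primitive at $v_i$.
Triangulate the new polygon by repeatedly cutting off a vertex of largest
value, and define $\varphi$ on the new edges by taking differences. These
$O(1/\varepsilon)$ edges all have $|\varphi|\le\varepsilon$. For small
$\varepsilon$, we thus obtain a triangulation of the sphere with
$\sum\varphi^2\le 6k\,\C(H)+3$.

With probability $(\Cr_{1/2}(H)/4)^2$, the ring $R_{2i-1}$ has black
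terminals and a black crossing, while $R_{2i}$ has white terminals and a
white crossing. An interface then runs between the two resulting cycles and
separates $T_0$ from $T_1$. Different values of $i$ give different
interfaces. By Corollary \ref{cor:loops},
\[
k\,\Cr_{1/2}(H)^2/16\le 6k\,\C(H)+4 .
\]
Now let $k\to\infty$.
\end{proof}

To pass to large $M$, we count {\bf crossing clusters}. These are the
components of the set of black inner vertices that are adjacent to both
terminals. Let $N$ be their number. The next argument is that of Glazman,
Harel and Zelesko \cite{GHZ}, transposed to a finite graph.

\begin{lem} \label{lem:many}
If $1-\Cr_{1/2}(H)\le(8n)^{-2n}$, then $\P_{1/2}(N\ge n)\ge 1/2$.
\end{lem}

\begin{proof}
For a set $I$ of edges at $s$, let $e^{-b(I)}$ be the probability that no
black crossing begins with an edge of $I$. The function $b$ is subadditive
by Harris's inequality, and it is at most $\log 2$ on single edges. On the
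set of all edges at $s$, it is at least $2n\log(8n)$. Going around $s$, we
can therefore cut off $2n$ successive intervals $I$ of edges, each with
$\log(4n)\le b(I)\le\log(8n)$.

With probability at least $1/2$, a black crossing starts in every
odd-numbered interval and a white crossing starts in every even-numbered
one. Suppose that two of these black crossings belonged to the same
cluster. A path in that cluster would form, together with $s$, a cycle that
separates the first edges of two white crossings. This is impossible,
because both white crossings reach $t$ without meeting the cycle again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:half}]
By Lemma \ref{lem:sqrt}, we may take $\eta(1/400)=1/2$. It suffices to pass
from $M$ to $2M$. Put $\eta:=\eta(M)$, let $\C(H)\le 2M$, and draw $H$ with
its terminals on the outer face, $s$ on the left and $t$ on the right. The
crossing clusters are then ordered from bottom to top. Select a crossing in
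each of them by a rule that depends only on the cluster. A crossing
$\gamma$ divides the other inner vertices into the set $\gamma^+$ above it
and the set $\gamma^-$ below it. By (\ref{eq:parallel}), one of
$H[\gamma^+]$ and $H[\gamma^-]$ has conductance at most $M$.

Reveal the clusters of the neighbours of $s$, from the bottom upwards,
until the $j$th crossing cluster has been found, and let $\gamma$ be its
selected crossing. The unrevealed vertices are still independent, and all
further crossing clusters consist of unrevealed vertices of $\gamma^+$. If
$\C(H[\gamma^+])\le M$, then the BK inequality bounds the conditional
probability of $i$ further crossing clusters by $\eta^i$. The same holds
from the top downwards. Applying both bounds to the $j$th of $n$ clusters,
with $j=\lceil n/2\rceil$, we get
\[
\P_{1/2}(N=n)\le\eta^{\lfloor n/2\rfloor}+\eta^{\lceil n/2\rceil-1}.
\]
Thus $\P_{1/2}(N\ge n)<1/2$ for some $n$ that depends only on $\eta$. By
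Lemma \ref{lem:many}, we may take $\eta(2M)=1-(8n)^{-2n}$.
\end{proof}

\section{Dimension two and the critical probability} \label{sect:main}

A nonnegative function $\rho$ on the inner vertices of a network is {\bf
admissible} if its sum along every crossing is at least $1$. The point of
the following proposition is that its exponent exceeds $2$.

\begin{prop} \label{prop:r}
For every $p\in(0,1/2)$ and $\Delta<\infty$, there are $r>2$ and $w_0>0$
with the following property. If the inner vertices of a network $H$ have
degrees at most $\Delta$, and some admissible $\rho$ satisfies
$\sum_v\rho(v)^r<w_0$, then $\Cr_p(H)\le 1/2$.
\end{prop}

The proof takes place in a square tiling. Below density $1/2$, a black path
is unlikely to traverse a region in which all tiles are small. The vertices
that matter therefore have large tiles nearby at many scales, and such
vertices occupy a set of dimension less than $2$.

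Let $H$ be a connected network with inner degrees at most $\Delta$, and
recall $f$, $g$ and $h$ from Section \ref{sect:networks}. For an inner
vertex $v$, let $Q_v$ be a largest tile among those of the edges at $v$.
Let $\sigma(v)$ be its side length, and let $z_v$ be a corner of $Q_v$ of
the form $(f(v),g(F))$, with $F$ a face at $v$. The tile of an edge is
chosen by at most two vertices. Distances in the plane will be measured in
the maximum norm. Tiles of consecutive edges at $v$ share a corner, so for
adjacent inner vertices,
\begin{equation} \label{eq:step}
|z_u-z_v|\le\Delta\bigl(\sigma(u)+\sigma(v)\bigr).
\end{equation}

A {\bf cell of generation $j$} is a square of the grid $4^{-j}\Z^2$ that
lies in $[0,1]\times\R$. Its {\bf core} is the concentric closed square of
half its side length, which is a union of four cells of generation $j+1$.
Given an integer $\ell\ge 1$, call a cell of generation $j$ {\bf fine} if
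none of its subcells of generation $j+\ell$ is contained in a tile.

\begin{lem} \label{lem:fine}
Given $p\in(0,1/2)$, $\Delta$ and $\delta>0$, one can choose $\ell$,
independently of $H$, so that the following holds. For every fine cell $Q$,
of generation $j$ say, there is an event $A_Q$ such that
\begin{itemize}
\item[(i)] $A_Q$ depends only on vertices $u$ for which $z_u$ lies in $Q$
but not in its core;
\item[(ii)] $A_Q$ occurs whenever a black crossing visits a vertex $v$ with
$z_v$ within distance $4^{-j-\ell}$ of the core;
\item[(iii)] $\P_p(A_Q)\le\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Translate and rescale so that $Q=[-16,16]^2$. Put
$\varepsilon:=64\cdot4^{-\ell}$ and $\mu:=2\Delta\varepsilon$, and take
$\ell$ so large that $\mu<1/1000$. A tile that meets $[-15,15]^2$ has side
less than $\varepsilon$, since otherwise it would contain a subcell of
generation $j+\ell$. Suppose that $z_v\in[-14,14]^2$. Following the chain
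of tiles around $v$, we see that they all have side less than $\varepsilon$
and lie in the interior of $Q$. In particular, $v$ is not adjacent to a
terminal. The chain continues around each neighbour $u$ of $v$, so that
$\sigma(u)<\varepsilon$ and $|z_u-z_v|\le\mu$.

Let $R\ge100\mu$ and $|z|+1.5R\le14$. Define $A(z,R)$ to be the event that
some black path of vertices $u$ with $R<|z_u-z|<1.5R$ starts at distance
less than $1.1R$ from $z$ and ends at distance more than $1.4R$. Because
steps have length at most $\mu$, any black path of inner vertices from
distance less than $1.1R$ to distance more than $1.4R$ contains such a
path. Hence $A_Q:=A(0,8)$ satisfies (i) and (ii).

We claim that there is a $c=c(\Delta)>0$ such that
\begin{equation} \label{eq:annulus}
\P_{1/2}\bigl(A(z,R)\bigr)\le1-c .
\end{equation}
To prove this, move the origin to $z$ and put
$W:=\{u\st|z_u|<1.5R\}$. On $A(z,R)$, one of the two coordinates of $z_u$,
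or its negative, rises from below $1.1R$ to above $1.4R$ along a black path
in $W$. We show that each of these four increasing events, if possible at
all, implies a black crossing of a network of bounded conductance. The two
signs are treated alike, so we take the positive one.

For the first coordinate, contract the connected sets $\{f\le1.1R\}$ and
$\{f\ge1.4R\}$ to $s$ and $t$. Delete all other vertices outside $W$, as
well as any edges between the two terminals. The result is a network, and
our path contains a black crossing of it.

For the second coordinate, call a face {\em low} if $g\le1.1R$ there, and
{\em high} if $g\ge1.4R$. Take $W$ as the set of inner vertices, and keep
those edges within $W$ that border no low or high face. Join one new
terminal to the vertices of $W$ on low faces, and another to those on high
faces. To see that this is a network, draw spanning trees of the low faces
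and of the high faces in the dual graph. They cross no edge that was kept,
they are joined by the edge dual to $st$, and we can contract them to the
new terminals. Our path starts on a low face and ends on a high one. A
minimal subpath with this property has at least three vertices, and its
interior vertices lie on no low or high face. It therefore gives a black
crossing.

In either case, apply to the relevant coordinate of $z_u$ the function that
equals $0$ below $1.2R$, equals $1$ above $1.3R$, and is linear in between.
As a test function for the conductance, it has no gradient on the edges at
the terminals. The tiles $Q_u$ with $u\in W$ lie in a square of side $4R$,
whence $\sum_{u\in W}\sigma(u)^2\le32R^2$. By (\ref{eq:step}), the
conductance is at most an absolute constant times $\Delta^3$. Proposition
\ref{prop:half} and Harris's inequality now give (\ref{eq:annulus}).

If $u$ is pivotal for $A(0,8)$, then a path that is black except possibly
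at $u$ leads from $u$ to distance at least $1.2$ from $z_u$. So
$A(z_u,2^{-i})$ occurs for all $i\ge1$ with $2^{-i}\ge100\mu$. These events
are independent, and their number tends to infinity with $\ell$. By
(\ref{eq:annulus}), the probability that $u$ is pivotal tends to $0$ as
$\ell\to\infty$, uniformly in $H$, $Q$, $u$ and densities at most $1/2$.
Integrate (\ref{eq:tal}) over $[p,1/2]$, using
$\P_{1/2}(A_Q)\le1-c$. This gives (iii) for large $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:r}]
Choose $\ell$ by Lemma \ref{lem:fine} with $\delta:=8^{-48}$. Below, $c$
and $C$ are positive constants that depend only on $p$ and $\Delta$. The
exponent $r\in(2,3]$ will be specified at the end, and $q:=r/(r-1)$.
Suppose that $\rho$ is admissible and $\Cr_p(H)>1/2$. We must bound
$w:=\sum_v\rho(v)^r>0$ from below.

Choose a set $U$ of inner vertices that maximizes
\[
\Cr_p(H[U])-\frac1{4w}\sum_{v\in U}\rho(v)^r .
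\]
Comparison with the set of all inner vertices shows that
$\Cr_p(H[U])\ge1/4$. We may assume that $H[U]$ is connected. For
$S\subseteq U$, comparison with $U\setminus S$ shows that
\begin{equation} \label{eq:optimal}
\sum_{v\in S}\rho(v)^r\le
4w\sum_{v\in S}\P_p\bigl(v\hbox{ lies on a black crossing of }H[U]\bigr).
\end{equation}
From now on we work with $H[U]$ and its tiling. By Lemma \ref{lem:sqrt},
the height $h=\C(H[U])$ of the tiling is at least $1/1600$. The gradient of
$f$ is a weighted sum of crossings, of total weight $h$, and the weight
passing through $v$ is at most $\Delta\sigma(v)$. Since $\rho$ is
admissible,
\begin{equation} \label{eq:length}
h\le\Delta\sum_{v\in U}\rho(v)\sigma(v).
\end{equation}

Let $U_0:=\{v\st\sigma(v)\ge4^{-\ell-1}\}$, and for $k\ge1$ let
\[
U_k:=\{v\st4^{-k-\ell-1}\le\sigma(v)<4^{-k-\ell}\}.
\]
For all $k\ge0$, we have $\sigma\le4^{-k}$ on $U_k$, and comparing areas
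gives $|U_k|\le Ch16^k$.

For a point $z$ on no grid line, let $Q_j(z)$ be the cell of generation $j$
that contains it. Call $z$ {\em $k$-good} if there are at least $k/16$
indices $j\in\{1,\ldots,k\}$ such that $Q_j(z)$ is fine and $z$ lies in its
core. For $k\ge1$, let $U_k'$ consist of those $v\in U_k$ for which $Q_v$
contains a $k$-good point. Put $U_0':=\emptyset$ and
$U_k'':=U_k\setminus U_k'$.

If $v\in U_k'$ lies on a black crossing, then by Lemma
\ref{lem:fine}(ii), the events $A_Q$ occur for at least $k/16$ specified
cells $Q$. Each of these cells lies in the core of the preceding one, so
the events are independent. Thus (\ref{eq:optimal}) yields
$\sum_{U_k'}\rho^r\le4w|U_k|\delta^{k/16}$. By H\"older's inequality and
$r\le3$,
\begin{equation} \label{eq:good}
\sum_{v\in U_k'}\rho(v)\sigma(v)
\le4^{-k}(4w)^{1/r}|U_k|\,\delta^{k/48}
\le Cw^{1/r}h\,2^{-k}.
\end{equation}

We bound $|U_k''|$ by the usual argument for sets that are porous at many
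scales; compare \cite{KR}. Let $k\ge1$. If $v\in U_k''$, then almost every
$z\in Q_v$ has two properties: it is not $k$-good, and $Q_{k+\ell}(z)$ is
contained in no tile. The second holds because the only candidate, $Q_v$,
is too small.

Pick $z$ uniformly in a cell of generation $0$. The events that $z$ lies in
the core of $Q_j(z)$ are independent, each of probability $1/4$. By
Hoeffding's inequality, fewer than $k/8$ of them occur for $1\le j\le k$
with probability at most $e^{-k/32}$. If at least $k/8$ occur and $z$ is
not $k$-good, then more than $k/16$ of the cells $Q_1(z),\ldots,Q_k(z)$ are
not fine. More than $k/(16\ell)$ of their indices then lie in one residue
class modulo $\ell$. Given a cell $Q_j(z)$ that is not fine, the
conditional probability that $Q_{j+\ell}(z)$ lies in a tile is at least
$16^{-\ell}$. Revealing the cells $\ell$ generations at a time, we find
that $z$ has both properties with probability at most
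\[
e^{-k/32}+\ell\,(1-16^{-\ell})^{k/(16\ell)}\le Ce^{-ck}.
\]

The tiling is covered by $\lceil h\rceil\le Ch$ cells of generation $0$.
Comparing areas again, we obtain $|U_k''|\le Ch(16e^{-c})^k$, and this
holds for $k=0$ as well. Since $h^{1/q}\le Ch$, H\"older's inequality gives
\begin{equation} \label{eq:bad}
\sum_{v\in U_k''}\rho(v)\sigma(v)
\le Cw^{1/r}h\left(\frac{(16e^{-c})^{1/q}}4\right)^k .
\end{equation}
The constant $c$ does not depend on $r$. Choose $r>2$ so close to $2$ that
$(16e^{-c})^{1/q}<4$. Sum (\ref{eq:good}) and (\ref{eq:bad}) over $k$ and
insert the result in (\ref{eq:length}). We get $h\le Cw^{1/r}h$, which is
the required lower bound on $w$.
\end{proof}

The isoperimetric hypothesis enters only through the next lemma. It is a
standard consequence of the coarea formula; for $r=2$, compare
Thomassen \cite{Tho}.

\begin{lem} \label{lem:flow}
Let $G$ be an infinite connected graph with degrees at most $\Delta$, let
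$r>1$, and suppose that $\iota_d(G)>0$ for some $d>r/(r-1)$. Then from any
vertex $o$, there is a unit flow $\theta$ to infinity with
$\sum_e|\theta(e)|^r<\infty$.
\end{lem}

\begin{proof}
Put $q:=r/(r-1)$. Let $u$ be a finitely supported function, and let $a_k$
be the $2^k$th largest value of $|u|$, counted with multiplicity. For
$a_{k+1}\le a<a_k$, the set $\{|u|>a\}$ has at least $2^k$ elements. It
lies in $\{|u|>a_{k+1}\}$, which has fewer than $2^{k+1}$. Integrate over
$a$ the number of edges leaving $\{|u|>a\}$, and apply H\"older's
inequality. This gives
\[
(a_k-a_{k+1})\,\iota_d(G)\,2^{k(1-1/d)}
\le(\Delta2^{k+1})^{1/r}\|\nabla u\|_q .
\]
As $1/r<1-1/d$, summation over $k$ shows that $|u(o)|\le a_0$ is at most a
constant times $\|\nabla u\|_q$. By the Hahn--Banach theorem, the
functional $\nabla u\mapsto-u(o)$ is represented by some $\theta\in\ell^r$.
Testing it on indicators of single vertices shows that $\theta$ has
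divergence $1$ at $o$ and $0$ elsewhere.
\end{proof}

A flow to infinity gives a length to every cycle around its source.
Proposition \ref{prop:r} can therefore exclude black cycles, and duality
then produces an infinite white cluster.

\begin{thm} \label{thm:main}
For every $p\in(0,1/2)$ and $\Delta<\infty$, there is a $d_0<2$ such that
$\pc(G)\le1-p$ for all plane triangulations $G$ with degrees at most
$\Delta$ and $\Dim(G)>d_0$. In particular, every plane triangulation of
bounded degree with $\Dim(G)\ge2$ satisfies
\[
\pc(G)\le\frac12 .
\]
\end{thm}

\begin{proof}
Take $r$ and $w_0$ from Proposition \ref{prop:r}, and put
$d_0:=r/(r-1)$. Let $\theta$ be the flow of Lemma \ref{lem:flow}, and
define $\rho(v):=\sum_{e\ni v}|\theta(e)|$. Then $\rho\in\ell^r$. Choose a
finite set $S$ of vertices, containing $o$, such that
\[
\sum_{v\notin S}\bigl(2\rho(v)\bigr)^r<w_0
\qquad\hbox{and}\qquad
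\rho(v)<1/10\ \hbox{ for } v\notin S .
\]
Let ${\cal T}$ be a finite set of triangles, connected in the dual graph,
that includes all triangles at vertices of $S$. Let $S'$ be the set of
vertices of the triangles in ${\cal T}$.

The sum of $\theta$ across a closed dual walk is its winding number around
$o$. Hence there is a function $\alpha$ from the triangles to $\R/\Z$ whose
increments across edges are given by $\theta$. Call a triangle {\em
selected} if its value is within $1/10$ of $0$.

We claim that infinitely many triangles can be reached from ${\cal T}$ by
dual paths through selected triangles. Otherwise these triangles, together
with ${\cal T}$, have as outer boundary a cycle that surrounds $o$ and
avoids $S$. None of the triangles that border its edges from the outside is
selected. But from one of these triangles to the next, going around their
common vertex on the outside, $\alpha$ changes by less than $1/10$, and the
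changes add up to $\pm1$. So one of them must be selected, a contradiction.

It follows that there is an infinite self-avoiding dual path that starts at
a triangle containing $o$, runs for a while in ${\cal T}$, and afterwards
uses only selected triangles outside ${\cal T}$. Extend it to a simple
curve $\lambda$ from $o$ to infinity. On the simply connected complement of
$\lambda$, the function $\alpha$ lifts to a real function on triangles and
half-triangles, which jumps by $1$ across $\lambda$. Along the part of
$\lambda$ outside ${\cal T}$, successive values differ by less than $1/10$.
We can thus normalize the lift to lie in $[-1/10,1/10]$ on one side of this
part, and in $[9/10,11/10]$ on the other.

Let $\Lambda$ be a finite set of vertices disjoint from $S'$. Form a
network with inner vertices $\Lambda$ by keeping the edges within $\Lambda$
that $\lambda$ does not cross. Each edge that $\lambda$ crosses falls into
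two halves, one on each side. If the half on the first side has its
endpoint in $\Lambda$, join that endpoint to $s$. Do the same for the
second side and $t$. Drawing the new edges alongside $\lambda$ shows that
this is indeed a network, and its inner degrees are at most $\Delta$.

The lift varies by at most $\rho(v)$ around a vertex $v\in\Lambda$, and
consecutive inner vertices of a crossing share a triangle or half-triangle.
So $\rho$ sums to at least $4/5$ along every crossing, and $2\rho$ is
admissible. By Proposition \ref{prop:r}, a black crossing has probability
at most $1/2$.

A cycle in $\Lambda$ that surrounds $o$ has algebraic intersection number
$\pm1$ with $\lambda$. Some arc of it between cyclically consecutive
passages through $\lambda$ therefore leaves $\lambda$ on one side and
returns on the other, and this arc is a crossing. Letting $\Lambda$
increase, we conclude that with probability at least $1/2$, no black cycle
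disjoint from $S'$ surrounds $o$. Independently, all of $S'$ is white with
positive probability. When both events occur, the white cluster of $o$ is
infinite. Since white vertices have density $1-p$, this proves
$\pc(G)\le1-p$. For the last assertion, let $p\uparrow1/2$.
\end{proof}

\begin{rmk}
The triangular lattice shows that the bound $1/2$ is attained. The theorem
applies, for instance, to the square lattice with one diagonal inserted in
each face according to a completely arbitrary rule. It also applies when
$\iota_2(G)=0$, as long as $\iota_d(G)>0$ for all $d<2$.
\end{rmk}

\section{Counterexamples below dimension two} \label{sect:example}

We now show that the number $2$ in the last assertion of Theorem
\ref{thm:main} cannot be lowered.

\begin{thm} \label{thm:example}
\leavevmode
\begin{itemize}
\item[(i)] For every $d\in(1,2)$, there is a plane triangulation $G$ of
bounded degree with $\iota_d(G)>0$ and $\pc(G)>1/2$.
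\item[(ii)] For every $p\in(0,1/2)$, there is a plane triangulation $G$ of
bounded degree with $\Dim(G)>1$ and $\pc(G)\ge1-p$.
\end{itemize}
All of these triangulations satisfy {\rm(\ref{eq:log})}.
\end{thm}

The construction makes long reliable connections out of unreliable vertices
by repeated substitution, an idea that goes back to Moore and Shannon
\cite{MS}. It depends on integers $n\ge1$ and $N\ge3$. In this section,
constants $C$ may depend on $n$ and $N$.

Let $H_n$ be the rhombus of $n\times n$ vertices in the triangular lattice,
with a terminal $s$ joined to its left column and a terminal $t$ joined to
its right column. It has $3n^2-2n+1$ edges, and its bounded faces are
triangles. The distance from $s$ to $t$ is $m:=n+1$, and both boundary
paths from $s$ to $t$ have this length. Put
\[
M:=N(3n^2-2n+1)>m^2,
\qquad
\kappa:=\frac{\log M}{\log m}>2 .
\]

Let $W_0$ be a path of two edges, with its ends as terminals. To obtain
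$W_j$, replace each edge of $H_n$ by $N$ parallel {\bf branches}. A branch
consists of an edge, a copy of $W_{j-1}$, and another edge, in series.
Thanks to the two extra edges, the degrees in $W_j$ are bounded
independently of $j$. There are $M$ copies of $W_{j-1}$ in $W_j$. The
distance $L_j$ between the terminals of $W_j$ is also the length of each of
its two boundary paths. It satisfies $L_0=2$ and $L_j=m(L_{j-1}+2)$, so it
is even and lies between $2m^j$ and $6m^j$.

For $j\ge1$, form a {\bf ring} from two copies of $W_j$ that share their
terminals $u_j$ and $v_j$. Draw the rings concentrically, tending to
infinity, and add the edges $u_ju_{j+1}$ and $v_jv_{j+1}$. Call the
resulting plane graph $X$.

Each face of $X$ is bounded by a cycle of even length at least $8$. Write
this length as $2(a+b)$, with $a,b\ge2$ and $|a-b|\le1$. Glue into the face
a grid of $a\times b$ unit squares, and divide each unit square into four
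triangles by a vertex at its centre. The result is a plane triangulation
$G=G(n,N)$ of bounded degree.

As in the proof of the identity in \cite{HJL}, we shall fill the holes of a
set and so reduce its isoperimetric ratio to the area enclosed by a cycle.

\begin{lem} \label{lem:area}
Every finite set $A$ of vertices of $G$ satisfies
$|A|\le C|\partial A|^\kappa$.
\end{lem}

\begin{proof}
Let $\omega_j$ be the number of triangles of $G$ in the bounded faces of a
copy of $W_j$. Apart from the faces of its copies of $W_{j-1}$, this graph
has at most $C$ bounded faces, each of perimeter at most $3(L_{j-1}+2)$.
Hence $\omega_j\le M\omega_{j-1}+Cm^{2j}$. Since $M>m^2$, it follows that
$\omega_j\le CM^j=Cm^{j\kappa}$. For the same reason, the outer boundary of
the $j$th ring has area at most $Cm^{j\kappa}$.

Consider first a cycle $\gamma$ of length $k$ in $X$. Suppose that it lies
in a copy of some $W_j$, and take $j$ minimal. Then $j\ge1$ and $\gamma$
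traverses a whole branch of that copy, so $k\ge m^{j-1}$. Its area is at
most $\omega_j\le Ck^\kappa$. If $\gamma$ lies in no such copy, let $j$ be
the largest index of a ring that it meets. Then $\gamma$ contains a path
from $u_j$ to $v_j$ in that ring, so $k\ge m^j$. Again its area is at most
$Ck^\kappa$.

Next, let $\gamma$ be a cycle of length $k$ in $G$. If it lies in a single
grid, then its area is at most $Ck^2$. Otherwise it consists of edges of
$X$ and of arcs, each passing through the interior of one grid and joining
two of its boundary vertices. The grids are nearly square, so the ends of
an arc of length $k_i$ are also joined by a path of length at most $Ck_i$
along the boundary of the grid. The arc and this path form a cycle of area
at most $Ck_i^2$.

Add all these cycles to $\gamma$ modulo $2$. What remains is an even set of
at most $Ck$ edges of $X$, and hence an edge-disjoint union of cycles of
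$X$. Area is subadditive, $k\mapsto k^\kappa$ is superadditive, and
$\kappa>2$. Thus $\gamma$ has area at most $Ck^\kappa$.

A finite nonempty connected set $A$ is surrounded by a cycle of length at
most $|\partial A|$, and $|A|$ is at most three times the area of that
cycle. This proves the lemma for connected sets. In general, sum over the
components $A_i$ of $A$, noting that
$\sum_i|\partial A_i|\le C|\partial A|$ because the degrees are bounded.
\end{proof}

\begin{lem} \label{lem:wire}
Suppose that $p\in(0,1)$ satisfies
\begin{equation} \label{eq:conditions}
\Cr_p(H_n)\ge p/2
\qquad\hbox{and}\qquad
3n^2(1-p^3/4)^N\le1/2 .
\end{equation}
Then $\pc(G)\ge1-p$.
\end{lem}

\begin{proof}
Let $a_j$ be the $\P_p$-probability that the terminals of $W_j$ are black
and are joined by a black path in $W_j$. Then $a_0=p^3$. For $j\ge1$, this
event is implied by three independent events: the terminals are black;
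$H_n$ has a black crossing; and each edge of $H_n$ has a branch whose copy
of $W_{j-1}$ realizes the corresponding event. Therefore
\[
a_j\ge p^2\,\Cr_p(H_n)\bigl(1-3n^2(1-a_{j-1})^N\bigr).
\]
By (\ref{eq:conditions}) and induction, $a_j\ge p^3/4$ for all $j$.

By Harris's inequality, each ring contains a black cycle around the centre
with probability at least $p^6/16$. The rings are disjoint, so a.s.\
infinitely many of them do. All white clusters are then finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By Lemma \ref{lem:area}, we have $\iota_d(G)>0$ for
$d\le\kappa/(\kappa-1)$. In particular, $\Dim(G)>1$ and (\ref{eq:log})
holds.

For (ii), take $n=1$. Then $\Cr_p(H_1)=p$, so (\ref{eq:conditions}) holds
for large $N$, and Lemma \ref{lem:wire} applies.

For (i), let $N=N(n)$ be the least integer $N\ge3$ with
$3n^2(255/256)^N\le1/2$. Then $N=O(\log n)$, whence $\kappa\to2$ as
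$n\to\infty$. Fix $n$ so large that $\kappa/(\kappa-1)>d$. The second
condition in (\ref{eq:conditions}) holds for all $p\ge1/4$. The rhombus has
either a black path from left to right or a white path from top to bottom,
but not both, so $\Cr_{1/2}(H_n)=1/2$ by symmetry. Since $\Cr_p(H_n)$ is a
polynomial in $p$, the first condition holds for some $p\in[1/4,1/2)$.
Lemma \ref{lem:wire} gives $\pc(G)\ge1-p>1/2$.
\end{proof}

Both theorems leave open the role of the degrees. The number $d_0$ in
Theorem \ref{thm:main} depends on $\Delta$, and the degrees in Theorem
\ref{thm:example}(i) grow as $d\uparrow2$.

\begin{quest}
Does $\Dim(G)\ge2$ imply $\pc(G)\le1/2$ for plane triangulations of
unbounded degree?
\end{quest}

\begin{quest}
Can the triangulations in Theorem \ref{thm:example}(i) be chosen with a
degree bound that does not depend on $d$?
\end{quest}

\begin{thebibliography}{99}
\small

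\bibitem{ABH} Angel, O., Benjamini, I. and Horesh, N. (2018) An
isoperimetric inequality for planar triangulations, {\sl Discrete Comput.
Geom.} {\bf 59}, 802--809.

\bibitem{Ben} Benjamini, I. (2018) Percolation and coarse conformal
uniformization, {\sl Contemp. Math.} {\bf 719}, 39--42.

\bibitem{BS} Benjamini, I. and Schramm, O. (1996) Percolation beyond
$\Z^d$, many questions and a few answers, {\sl Electron. Commun. Probab.}
{\bf 1}, 71--82.

\bibitem{BSST} Brooks, R.L., Smith, C.A.B., Stone, A.H. and Tutte, W.T.
(1940) The dissection of rectangles into squares, {\sl Duke Math. J.}
{\bf 7}, 312--340.

\bibitem{GP} Georgakopoulos, A. and Panagiotis, C. (2018) Analyticity
results in Bernoulli percolation, \texttt{arXiv:1811.07404}.

\bibitem{GHZ} Glazman, A., Harel, M. and Zelesko, N. (2025) Planar
percolation and the loop ${\rm O}(n)$ model, \texttt{arXiv:2508.20917}.

\bibitem{Gr} Grimmett, G.R. (1999) {\sl Percolation}, 2nd ed., Springer,
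Berlin.

\bibitem{HJL} H\"aggstr\"om, O., Jonasson, J. and Lyons, R. (2002) Explicit
isoperimetric constants and phase transitions in the random-cluster model,
{\sl Ann. Probab.} {\bf 30}, 443--473.

\bibitem{HP} Haslegrave, J. and Panagiotis, C. (2021) Site percolation and
isoperimetric inequalities for plane graphs, {\sl Random Structures
Algorithms} {\bf 58}, 150--163.

\bibitem{Kes} Kesten, H. (1982) {\sl Percolation Theory for
Mathematicians}, Birkh\"auser, Boston.

\bibitem{KS} Khristoforov, M. and Smirnov, S. (2021) Percolation and
$O(1)$ loop model, \texttt{arXiv:2112.04612}.

\bibitem{KR} Koskela, P. and Rohde, S. (1997) Hausdorff dimension and mean
porosity, {\sl Math. Ann.} {\bf 309}, 593--609.

\bibitem{Koz} Kozma, G. (2007) Percolation, perimetry, planarity, {\sl Rev.
Mat. Iberoam.} {\bf 23}, 671--676.

\bibitem{MS} Moore, E.F. and Shannon, C.E. (1956) Reliable circuits using
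less reliable relays, {\sl J. Franklin Inst.} {\bf 262}, 191--208 and
281--297.

\bibitem{Pel} Peled, R. (2020) On the site percolation threshold of circle
packings and planar graphs, \texttt{arXiv:2001.10855}.

\bibitem{Smi} Smirnov, S. (2001) Critical percolation in the plane:
conformal invariance, Cardy's formula, scaling limits, {\sl C. R. Acad.
Sci. Paris S\'er. I Math.} {\bf 333}, 239--244.

\bibitem{Tal} Talagrand, M. (1994) On Russo's approximate zero-one law,
{\sl Ann. Probab.} {\bf 22}, 1576--1587.

\bibitem{Tho} Thomassen, C. (1992) Isoperimetric inequalities and transient
random walks on graphs, {\sl Ann. Probab.} {\bf 20}, 1592--1600.

\end{thebibliography}
\end{document}
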